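\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\hR}{\mathfrak h_{\mathbb R}}
\newcommand{\n}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\rh}{\rho^\vee}
\newcommand{\cW}{\mathcal W}
\newcommand{\La}{\Lambda}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}

\title[Toda systems with unbounded mass]{Blowup of Toda systems with unbounded mass: W-invariants, Weyl reflections, and entire solutions}
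\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the blowup of constant-coefficient Toda systems for all simple Lie algebras when the masses are unbounded. After division by the size of the gradient, the solutions converge to a Lipschitz map. Outside a discrete set, this map is locally the minimum of Weyl translates of one harmonic map. The mass concentrates on analytic arcs, and its line density is the difference of two Weyl-conjugate vectors. We determine exactly which pairs of vectors occur: they are those joined by a descending chain of reflections. The same estimates classify, with no mass assumption, the entire solutions that have one component bounded above, and they give all possible growth rates of the mass. The proof compares a solution with the singular values of the holomorphic frame attached to its $W$-invariants. As an application, we describe the infinite-mass alternative of Nagasaki and Suzuki for the Gelfand problem in every smooth bounded planar domain.
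\end{abstract}
\maketitle

\section{Introduction and main results}

When a sequence of solutions of a Toda system has bounded masses, it blows up at finitely many points, and the Weyl group governs the result. For constant coefficients and bounded boundary oscillation, Nie \cite{Nie} used the holomorphic $W$-invariants to show that every local mass has the form $p-wp$, where $p$ encodes the source and $w$ is a Weyl group element. In this paper we drop the mass bound. The mass then concentrates along curves, and we find the law that it obeys there.

Let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra $\g$ of rank $n$. We consider smooth solutions of
\begin{equation}\label{toda}
 \Delta u_i+4\sum_j a_{ij}e^{u_j}=0,\qquad 1\le i\le n,
\end{equation}
in a domain $\Omega\subset\C$, with $\Delta=4\p\pb$. Singular sources of any strength are allowed, by removing them from $\Omega$.

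The theory with bounded mass starts from Brezis--Merle \cite{BM} and Li--Shafrir \cite{LS}. For systems it includes the classification and the total masses of entire solutions \cite{JW,LWY,KLNW}, the local masses \cite{LYZ,Nie}, and the recent $SU(3)$ degree formulas \cite{LLWYZ}. Much less is known without that bound. For the Gelfand problem, Nagasaki--Suzuki \cite{NS} showed that a blowup sequence either concentrates at finitely many points or has mass tending to infinity. Kowalczyk--Pistoia--Vaira \cite{KPV} constructed a sequence of the second kind in doubly connected domains. In the whole plane, Eremenko \cite{Er} treated type $A_n$ under polynomial growth of the mass. Eremenko--Gui--Li--Xu \cite{EGLX} classified the solutions of the Liouville equation that are bounded above; see also \cite{BEL}. We know of no earlier classification of infinite-mass limits for systems, or of their solutions bounded above.

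Let $\h$ be a Cartan subalgebra with real form $\hR$, and let $W$ be the Weyl group. The simple roots, simple coroots and fundamental weights are $\alpha_i$, $h_i$, $\omega_i$, with $a_{ij}=\alpha_i(h_j)$. Define $\rh$ by $\alpha_i(\rh)=1$, and let $s_\beta$ be the reflection in a root $\beta$. We order $\hR$ by declaring $x\le x'$ if $\omega_i(x)\le\omega_i(x')$ for all $i$. Let $I_1,\dots,I_n$ be basic invariant polynomials, of degrees $d_a$. We encode a solution by
\[
 U=\sum_iU_ih_i,\qquad u_i=\alpha_i(U),\qquad\text{so that}\qquad \Delta U_i=-4e^{u_i}.
\]
Its $W$-invariants $W_a[u]$ are holomorphic functions, recalled in \eqref{DS} below.

Our only hypothesis on a sequence $u^k$ is a choice of scale $\La_k\to\infty$ such that
\begin{equation}\label{scale}
 \sup_k\frac1{\La_k}\int_{\Omega'}|\nabla U^k|\,dA<\infty\qquad\text{for every }\Omega'\Subset\Omega.
\end{equation}
In a smooth bounded domain with bounded boundary oscillation, Green's formula shows that the total mass is such a scale whenever it tends to infinity.

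Call a triple $(\tau,p_-,p_+)\in\hR^3$ \emph{admissible} if there are $m\ge0$, positive roots $\beta_1,\dots,\beta_m$, and vectors $p_-=p_0,p_1,\dots,p_m=p_+$ with
\begin{equation}\label{chain}
 p_j=s_{\beta_j}p_{j-1},\qquad \beta_j(\tau)=0,\qquad \beta_j(p_{j-1})>0 .
\end{equation}
In particular $p_+=wp_-$ for some $w\in W$ fixing $\tau$.

\begin{theorem}\label{main}
Let $u^k$ solve \eqref{toda} and satisfy \eqref{scale}. Along a subsequence there are constants $c_k\in\hR$ and a locally Lipschitz map $U^\infty:\Omega\to\hR$ such that $\La_k^{-1}U^k-c_k\to U^\infty$ in $L^1_{\rm loc}$ and
\[
 \frac1{\pi\La_k}\sum_ie^{u_i^k}h_i\,dA\ \rightharpoonup\ \nu=\sum_i\nu_ih_i=-\frac1{4\pi}\Delta U^\infty .
\]
There is a discrete set $Z\subset\Omega$ for which the following hold.
\begin{enumerate}
\item $\La_k^{-d_a}W_a[u^k]$ converges locally uniformly to a holomorphic function $Q_a$, and $I_a(-\p U^\infty)=Q_a$ almost everywhere.
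\item Near each point of $\Omega\setminus Z$ there are a harmonic map $H$ into $\hR$, a set $W'\subset W$, and constants $c_w\in\hR$ with
\begin{equation}\label{fold}
 U^\infty=\min_{w\in W'}\,(wH+c_w).
\end{equation}
The minimum is a least element: at each point, one $w$ attains it for all components.
\item The measure $\nu$ has no atoms. In $\Omega\setminus Z$ it is carried by a locally finite union of analytic arcs, each a level curve of $\alpha(H)$ for some root $\alpha$. On an arc, let $\tau$ be the tangential derivative of $U^\infty$. Let $p_-$ and $p_+$ be its one-sided derivatives along the normal that points from the minus side to the plus side. Then
\begin{equation}\label{density}
 \nu=\frac1{4\pi}(p_--p_+)\,ds,\qquad\text{and }(\tau,p_-,p_+)\text{ is admissible.}
\end{equation}
\item If $D\subset\Omega$ is open and $\nu_i(D)>0$, then $\liminf_k\La_k^{-2}\sup_De^{u_i^k}>0$.
\end{enumerate}
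\end{theorem}

Formula \eqref{density} is the analogue on curves of the law $p-wp$ at points. The chain condition is stronger than Weyl conjugacy together with positivity of the mass (Section~\ref{sec:A3}), and there is no further local restriction on the triple.

\begin{theorem}\label{real}
For every admissible triple there are entire solutions $u^k$ satisfying \eqref{scale} with $\La_k=k$, whose limit is $U^\infty(x+iy)=x\tau+yp_\pm$ for $\pm y\ge0$.
\end{theorem}

To state the results on entire solutions, let $G$ be the simply connected group of $\g$, with compact form $K$, Borel subgroup $B$, and unipotent subgroups $N_\pm$. Let $V_i$ be the fundamental representations, with $K$-invariant norms and unit highest weight vectors $v_i$. Choose Chevalley generators with $e_j^*=f_j$, and put $f=\sum f_j$. Fix a homogeneous Kostant slice $\mathfrak s=\operatorname{span}\{E_a\}$, so that $\g=[f,\g]\oplus\mathfrak s$ and $[\rh,E_a]=(d_a-1)E_a$. Normalize the invariants by $I_a(f+\sum t_bE_b)=t_a$; see \cite{Ko} and \cite[Section~3.1]{Nie}. Write $\sigma_i(R)=\pi^{-1}\int_{B_R}e^{u_i}$.

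\begin{theorem}\label{entire}
Let $u$ solve \eqref{toda} in $\C$. Exactly one of the following holds.
\begin{enumerate}
\item All $W_a$ vanish, and every $\sigma_i$ is bounded.
\item The $W_a$ are polynomials, not all zero. With $\theta=\max_a(\deg W_a)/d_a$, for every $i$ and all large $R$,
\[
 C^{-1}R^{1+\theta}\le\sigma_i(R)\le CR^{1+\theta},\qquad \sup_{B_R}u_i\ge2\theta\log R-C .
\]
\item Some $W_a$ is transcendental, and every $\sigma_i(R)$ grows faster than any power of $R$.
\end{enumerate}
Moreover, the following are equivalent: one component $u_i$ is bounded above; all components are bounded above; all $W_a$ are constant;
\begin{equation}\label{orbit}
 e^{-U_i(z)}=\|g\exp(zX)v_i\|^2\quad(1\le i\le n)\qquad\text{for some }g\in G,\ X\in f+\mathfrak s .
\end{equation}
These solutions correspond bijectively to the pairs $(Kg,X)\in K\backslash G\times(f+\mathfrak s)$.
\end{theorem}

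Thus $\sigma_i(R)=o(R)$ for one $i$ already forces finite mass. If $\mathsf h=\max d_a$ is the Coxeter number, then $\sigma_i(R)=o(R^{1+1/\mathsf h})$ forces \eqref{orbit}. Both thresholds are sharp, since all entire functions $W_a$ occur by Lemma~\ref{frame}.

In rank one, Theorem~\ref{main} gives the following description of the infinite-mass alternative in \cite{NS}.

\begin{corollary}\label{gelfand}
Let $\Omega$ be a smooth bounded planar domain. Suppose that
\[
 -\Delta v_k=\lambda_ke^{v_k}\ \text{in }\Omega,\qquad v_k=0\ \text{on }\p\Omega,\qquad m_k=\lambda_k\int_\Omega e^{v_k}\to+\infty .
\]
Along a subsequence, $v_k/m_k\to v$ in $L^1(\Omega)$, where $q=(\p v)^2$ is holomorphic in $\Omega$ and has no zeros on $\p\Omega$. The measures $m_k^{-1}\lambda_ke^{v_k}dA$ converge to the probability measure $4|q|^{1/2}ds$ on a finite graph $\Gamma\Subset\Omega$ made of trajectories $q\,dz^2<0$.

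If $\Omega$ is conformal to $\{1<|\zeta|<R\}$, then the whole sequence converges, $\Gamma=\{|\zeta|=\sqrt R\}$, and the limit measure is $d\arg\zeta/2\pi$.
\end{corollary}

Such sequences exist in every domain that is not simply connected, by the degree formula of Chen--Lin \cite{CL}. The last assertion says that in a doubly connected domain there is only one possible concentration curve, which is therefore the one in \cite{KPV}.

We now outline the proof. The Drinfeld--Sokolov gauge \cite{DS}, as recalled in \cite{KLNW,Nie}, is the unique map $M:\Omega\to N_+$ with
\begin{equation}\label{DS}
 M(\p+f-\p U)M^{-1}=\p+f+\sum_aW_aE_a .
\end{equation}
Put $\cW=\max_a|W_a|^{1/d_a}$. Each solution has a local holomorphic \emph{frame} $\Psi$, with values in $G$, such that
\begin{equation}\label{psi}
 \Psi^{-1}\Psi'=f+\sum_aW_aE_a,\qquad e^{-U_i}=\|\Psi v_i\|^2 .
\end{equation}
The Cartan projection $\mu(g)$ of $g\in G$ is the dominant element with $g\in Ke^{\mu(g)}K$. Equivalently, $\omega_i(\mu(g))=\log\|g\|_{V_i}$, the logarithm of the operator norm. Hence
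\begin{equation}\label{mulip}
 |\mu(gg')-\mu(g)|\le C|\mu(g')| .
\end{equation}
The first step replaces the solution by the Cartan projection of its frame. This removes the bubbles, however small they are.

\begin{proposition}[Asymptotics on the small scale]\label{small}
Let $\La\ge2$, and put $\Xi=\mu(\Psi\La^{\rh})$. If $\cW\le b\La$ on $B_{2/\La}(z_0)$, then $\Xi$ is $C\La$-Lipschitz on that disk and
\[
 \La^2\int_{B_{1/\La}(z_0)}\bigl|U+2\Xi-2(\log\La)\rh\bigr|\,dA\le C,
\]
where $C$ depends only on $\g$ and $b$.
\end{proposition}

The second step finds the frame on a disk of fixed size.

\begin{proposition}[Asymptotics on a fixed disk]\label{wkb}
Let holomorphic maps $X_k:\Omega\to\g$ converge locally uniformly to $X$, and let $\La_k\to\infty$. Let $Z$ be the discrete set where the multiplicity of the eigenvalue $0$ of $\ad X(z)$ exceeds its minimum over $\Omega$. Suppose $\Phi_k^{-1}\Phi_k'=\La_kX_k$ near a point $z_0\notin Z$. Then, on a disk $D$ about $z_0$ and along a subsequence,
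\[
 \Phi_k(z)=g_k\exp\Bigl(\La_k\int_{z_0}^z\phi\Bigr)R_k(z),\qquad \sup_D|\mu(R_k)|=o(\La_k),
\]
where $g_k\in G$, and $\phi:D\to\h$ is holomorphic with $I_a(\phi)=I_a(X)$.
\end{proposition}

The third step shows that the $W$-invariants are controlled by the solution, and even by a single potential $U_i$.

\begin{proposition}\label{apriori}
If $u$ solves \eqref{toda} near $\overline B_1$, then for every $i$, with $C=C(\g)$,
\begin{gather}
 \sup_{B_{1/2}}\cW\le C\Bigl(1+\min\Bigl\{\int_{B_1}|\nabla U|,\ \Bigl(-\int_{B_1}U_i\Bigr)^{+}\Bigr\}\Bigr),\label{Wbound}\\
 \int_{B_{1/2}}e^{u_i}\le C\Bigl(1+\sup_{B_1}\cW\Bigr).\label{massbound}
\end{gather}
\end{proposition}

Several ingredients come from elsewhere. The frame goes back to Leznov--Saveliev \cite{LSav}. Proposition~\ref{wkb} is a version of Sibuya's splitting theorem (see \cite{Wa}), proved here without an asymptotic expansion of the coefficients. The link between such asymptotics and Cartan projections is due to Katzarkov--Noll--Pandit--Simpson \cite{KNPS}, and our arcs resemble the walls of spectral networks \cite{GMN}. Condition \eqref{chain} is the chain condition for folded paths in buildings \cite{KM}. For explicit radial Toda solutions, a related picture of a ray crossing Weyl chambers appears in \cite{Nie2}. The quadratic case of Theorem~\ref{main}(1) parallels the stationarity of limiting Ginzburg--Landau vorticities \cite{SS}, and limits that are maxima of harmonic functions occur in \cite{BR}.

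We do not treat variable coefficients. In rank at least two we also do not claim that the family of arcs is finite near a point of $Z$.

Section~\ref{sec:asym} proves Propositions~\ref{small} and~\ref{wkb}. Section~\ref{sec:weyl} proves Theorems~\ref{main} and~\ref{real} and Proposition~\ref{apriori}. Section~\ref{sec:entire} treats entire solutions. Section~\ref{sec:ex} contains the global problems and examples.

\section{Asymptotics on the two scales}\label{sec:asym}

\subsection{The holomorphic frame}
We include the proof of the following known fact to fix conventions.

\begin{lemma}\label{frame}
On a simply connected domain, every solution has a holomorphic frame \eqref{psi}, unique up to a constant left factor in $K$. Conversely, for any holomorphic functions $W_a$, any $G$-valued solution $\Psi$ of the first equation in \eqref{psi} defines, by the second, a solution of \eqref{toda} with these $W$-invariants.
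\end{lemma}

\begin{proof}
Put $\mathcal A_z=-\frac12\p U+\sum_je^{u_j/2}f_j$ and $\mathcal A_{\bar z}=-\mathcal A_z^*$. Then
\[
 \p\mathcal A_{\bar z}-\pb\mathcal A_z+[\mathcal A_z,\mathcal A_{\bar z}]=\p\pb U+\sum_je^{u_j}h_j .
\]
So $u$ is a solution exactly when $\mathcal A=\kappa^{-1}d\kappa$ for a map $\kappa$ into $K$. In that case $\Theta=\kappa e^{-U/2}$ satisfies $\Theta^{-1}\p\Theta=f-\p U$ and $\Theta^{-1}\pb\Theta\in\n_+$. By \eqref{DS}, $\Psi=\Theta M^{-1}$ satisfies \eqref{psi} with $\Psi'=\p\Psi$, and $\eta=\Psi^{-1}\pb\Psi\in\n_+$. Flatness gives
\[
 \p\eta+\Bigl[f+\sum W_aE_a,\eta\Bigr]=\sum\pb W_a\,E_a .
\]
If $\eta_m$ is the lowest component of $\eta$ in the grading by $\rh$, then $[f,\eta_m]\in\mathfrak s\cap[f,\g]=0$. Since $\ad f$ is injective on $\n_+$, we get $\eta=0$. Thus $\Psi$ is holomorphic.

Conversely, write the Iwasawa decomposition of $\Psi$ as $\kappa e^{-U/2}M^{-1}$. Then
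\[
 \kappa^{-1}\pb\kappa\in\tfrac12\pb U+\n_+,\qquad \kappa^{-1}\p\kappa\in\sum_je^{u_j/2}f_j+\fb .
\]
Since $\kappa^{-1}\p\kappa=-(\kappa^{-1}\pb\kappa)^*$, this forces $\kappa^{-1}d\kappa=\mathcal A$. Hence $u$ is a solution, $M$ satisfies \eqref{DS}, and $\kappa$ is determined by $u$ up to a constant.
\end{proof}

In particular, the function $\Xi$ of Proposition~\ref{small} is defined on any domain. The rescaled solution $u(z_0+ry)+2\log r$ has potential, frame, and invariants
\begin{equation}\label{rescale}
 U(z_0+ry)+2(\log r)\rh,\qquad \Psi(z_0+ry)\,r^{-\rh},\qquad r^{d_a}W_a(z_0+ry).
\end{equation}

\subsection{The small scale}
We need the standard fact that an oper is generically transverse to any fixed flag; compare \cite{Fr}. We write $\dot w\in K$ for a representative of $w\in W$.

\begin{lemma}\label{nonzero}
If $Y$ is a holomorphic map from a disk to $G$ with $Y^{-1}Y'\in f+\fb$, then $\langle Yv_i,v_i\rangle\not\equiv0$.
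\end{lemma}

\begin{proof}
On some open set, $Y$ stays in a single Bruhat cell $N_-\dot wB$. At a point $Y=n\dot wb$, tangency to the cell gives
\[
 \Ad(b)(Y^{-1}Y')\in\Ad(\dot w^{-1})\n_-+\fb .
\]
The left side has a nonzero component along each $f_j$, and the right side is a sum of $\h$ and root spaces. Hence $w\alpha_j>0$ for all $j$, so $w=1$. The function $\langle gv_i,v_i\rangle$ does not vanish on $N_-B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
By \eqref{rescale} with $r=1/\La$, it suffices to consider a solution on $B_2$ with $\cW\le b$. We must show that $\mu(\Psi)$ is $C$-Lipschitz and that $\|U+2\mu(\Psi(0))\|_{L^1(B_1)}\le C$. The first claim follows from \eqref{psi}, \eqref{mulip}, and Gronwall's inequality.

Write $\Psi=\kappa_1e^{\mu_0}\kappa_2Y$ with $\kappa_1,\kappa_2\in K$, $\mu_0=\mu(\Psi(0))$, and $Y(0)=1$. Put $\chi=\langle\kappa_2Yv_i,v_i\rangle$. Then
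\[
 e^{\omega_i(\mu_0)}|\chi|\le e^{-U_i/2}\le Ce^{\omega_i(\mu_0)} .
\]
As $\kappa_2$ ranges over $K$ and the $W_a$ range over all holomorphic functions with $\cW\le b$, the functions $\chi$ form a compact set for locally uniform convergence on $B_2$. By Lemma~\ref{nonzero}, this set does not contain $0$. Hence $\log|\chi|$ is uniformly bounded in $L^1(B_1)$, which proves the second claim.
\end{proof}

\subsection{A fixed disk}
\begin{proof}[Proof of Proposition~\ref{wkb}]
The set $Z$ is the zero set of the lowest coefficient of $\det(t-\ad X)$ that does not vanish identically, so it is discrete. After multiplying $\Phi_k$ on the right by a constant, we may assume that the semisimple part of $X_0=X(z_0)$ lies in $\h$. Let $\fl$ be its centralizer and $\fm$ the sum of the remaining root spaces. Then $X_0\in\fl$, and $\ad X_0$ is invertible on $\fm$.

\emph{Step 1: a right inverse.} Take an open square centered at $z_0$, turned so that no side is a level line of $\re(cz)$ for any eigenvalue $c$ of $\ad X_0$ on $\fm$. Let $z_c$ be the vertex where $\re(cz)$ is least. For $z$ in the square and $\zeta\in[z_c,z]$ we have $\re c(z-\zeta)\ge\delta_0|z-\zeta|$, with $\delta_0>0$ independent of the side length. If $\eta$ is bounded and holomorphic with values in the generalized $c$-eigenspace, then
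\[
 \xi(z)=\La_k\int_{z_c}^ze^{-\La_k(z-\zeta)\ad X_0}\eta(\zeta)\,d\zeta
\]
solves $\La_k^{-1}\xi'+[X_0,\xi]=\eta$. Summing over $c$ gives a right inverse for this operator on $\fm$-valued functions. It satisfies
\[
 \|\xi\|_*:=\|\xi\|_\infty+\La_k^{-1}\|\xi'\|_\infty\le C_0\|\eta\|_\infty ,
\]
with $C_0$ independent of $k$ and of the side length.

\emph{Step 2: reduction to $\fl$.} We seek a holomorphic $\fm$-valued $\xi_k$ such that
\[
 B_k:=e^{-\ad\xi_k}X_k+\La_k^{-1}e^{-\xi_k}(e^{\xi_k})'
\]
takes values in $\fl$. This equation has the form $\La_k^{-1}\xi'+[X_0,\xi]=\mathcal N_k(\xi)$. If $\epsilon$ is the supremum of $|X_k-X_0|$ on the square, then $\|\mathcal N_k(0)\|_\infty\le C\epsilon$. On the ball $\|\xi\|_*\le\delta$, the map $\mathcal N_k$ has Lipschitz constant at most $C(\delta+\epsilon)$. Fix $\delta$ small, then take the square small and $k$ large. The contraction principle gives $\xi_k$ with $\|\xi_k\|_*\le\delta$.

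By Montel's theorem and the Cauchy estimates, along a subsequence $\xi_k\to\xi$ and $B_k\to B_\infty=e^{-\ad\xi}X$ locally uniformly. Since $B_\infty$ is $\fl$-valued and close to $X_0$, the map $\ad B_\infty(z)$ is invertible on $\fm$. Since $z_0\notin Z$, its eigenvalue $0$ has multiplicity at least $\dim\fl$. So it is nilpotent on $\fl$. Hence $B_\infty=\phi+B^0$, where $\phi$ lies in the center of $\fl$, which is contained in $\h$, and $B^0\in[\fl,\fl]$ is nilpotent. In particular $I_a(\phi)=I_a(X)$.

\emph{Step 3: the remainder.} Let $m_k^{-1}m_k'=\La_k(B_k-\phi)$ with $m_k(z_0)=1$. As $\phi$ is central in $\fl$,
\[
 \Phi_ke^{\xi_k}=g_k\exp\Bigl(\La_k\int_{z_0}^z\phi\Bigr)m_k
\]
for a constant $g_k$. Let $D$ be a disk about $z_0$ that is relatively compact in the square. Fix $T>2$ and cut $[z_0,z]$ into at most $1+C\La_k/T$ pieces of length at most $T/\La_k$. On each piece the propagator of $m_k$ in $V_i$ is $e^{tB^0(\zeta)}+o(1)$, for some $|t|\le T$ and a point $\zeta$ of the piece. By nilpotency its norm is at most $CT^{\dim V_i}$. Thus
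\[
 \limsup_k\La_k^{-1}\sup_D|\mu(m_k)|\le C\,T^{-1}\log T .
\]
Let $T\to\infty$ and put $R_k=m_ke^{-\xi_k}$.
\end{proof}

\section{W-invariants and Weyl reflections}\label{sec:weyl}

In Sections~\ref{sec:fold}--\ref{sec:height} we prove the conclusions of Theorem~\ref{main} with \eqref{scale} replaced by
\begin{equation}\label{Wscale}
 \sup_k\La_k^{-1}\sup_{\Omega'}\cW[u^k]<\infty\qquad\text{for every }\Omega'\Subset\Omega.
\end{equation}
Section~\ref{sec:apriori} then derives \eqref{Wscale} from \eqref{scale}.

\subsection{The minimum formula}\label{sec:fold}
By Montel's theorem we may assume $\La_k^{-d_a}W_a[u^k]\to Q_a$. The maps $\Phi_k=\Psi_k\La_k^{\rh}$ satisfy $\Phi_k^{-1}\Phi_k'=\La_kX_k$, where
\[
 X_k=f+\sum_a\La_k^{-d_a}W_a[u^k]E_a\longrightarrow X=f+\sum_aQ_aE_a .
\]
Put $\Xi_k=\mu(\Phi_k)$. By Proposition~\ref{small} and a covering argument, the maps $\Xi_k/\La_k$ are locally uniformly Lipschitz and
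\begin{equation}\label{compare}
 \|U^k+2\Xi_k\|_{L^1(\Omega')}=O(\log\La_k).
\end{equation}
Along a subsequence and for suitable $c_k$, the maps $-2\Xi_k/\La_k-c_k$ converge locally uniformly to a locally Lipschitz $U^\infty$. By \eqref{compare}, $U^k/\La_k-c_k\to U^\infty$ in $L^1_{\rm loc}$. The mass measures converge as distributions, hence weakly, since they are positive. The Lipschitz bound gives $\nu_i(B_r)\le Cr$ locally, so there are no atoms.

\begin{lemma}\label{cartan}
For $g\in G$ define $a_w(g)\in\hR$ by $\omega_i(a_w(g))=\log\|g\dot w^{-1}v_i\|$. For every $x\in\hR$ we have $\mu(ge^x)\ge wx+a_w(g)$ for all $w\in W$. For at least one $w$, the two sides differ by at most $C(\g)$.
\end{lemma}

\begin{proof}
We have $\log\|ge^x\dot w^{-1}v_i\|=\omega_i(wx+a_w(g))$, which gives the inequality. Write $ge^x=\kappa_1e^{\mu}\kappa_2$. Then
\[
 \|ge^x\dot w^{-1}v_i\|\ge e^{\omega_i(\mu)}|\langle\kappa_2\dot w^{-1}v_i,v_i\rangle| .
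\]
If $\kappa_2\in N_-\dot wB$, then $\kappa_2\dot w^{-1}\in N_-B$, so the last factor is nonzero for all $i$. By compactness of $K$, the quantity $\max_w\min_i|\langle\kappa_2\dot w^{-1}v_i,v_i\rangle|$ has a positive lower bound.
\end{proof}

Let $Z$, $z_0$, $D$, $\phi$, $g_k$ be as in Proposition~\ref{wkb}, and put $H=-2\re\int_{z_0}^z\phi$. Thus $\p H=-\phi$. Since $\exp(i\hR)\subset K$, \eqref{mulip} gives
\[
 \Xi_k=\mu\bigl(g_ke^{-\La_kH/2}\bigr)+o(\La_k)\qquad\text{on }D .
\]
Pass to a subsequence along which each $(a_w(g_k)-\mu(g_k))/\La_k$ either converges, to $b_w$ say, or tends to infinity in norm. Let $W'$ be the set of $w$ of the first kind.

For fixed $x$, the sequence $(\mu(g_ke^{\La_kx})-\mu(g_k))/\La_k$ is bounded by \eqref{mulip}. So the element $w$ that gives near equality in Lemma~\ref{cartan} lies in $W'$ for large $k$. Therefore $\{wx+b_w:w\in W'\}$ has a greatest element, and the sequence converges to it. Taking $x=-H/2$ proves \eqref{fold}, in the form
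\begin{equation}\label{F}
 U^\infty=F\circ H,\qquad F(x)=\min_{w\in W'}(wx+c_w).
\end{equation}
The least element exists for \emph{every} $x\in\hR$. Almost everywhere in $D$ we have $-\p U^\infty\in W\phi$, so $I_a(-\p U^\infty)=Q_a$. This proves parts (1) and (2).

\subsection{The masses on the arcs}
Each $\omega_i\circ F$ is concave. Two different maps $wx+c_w$ and $w'x+c_{w'}$ can agree on a hyperplane only if $w^{-1}w'$ is a reflection, and then the hyperplane has the form $\{\alpha=\text{const}\}$. On each cell cut out by these finitely many hyperplanes, the minimizing $w$ is locally constant outside a finite union of subspaces of codimension at least two. So $F$ is given by a single $w$ on the closure of the cell.

Remove from $D$ the preimages under $H$ of those hyperplanes for which $\alpha(H)$ is not constant. They form a locally finite union of analytic arcs, which we cut at their intersections. Each remaining component is mapped by $H$ into the closure of one cell, so $U^\infty$ is harmonic there. The formula for $\nu$ in \eqref{density} is now the jump formula for $\Delta U^\infty$.

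To prove admissibility, fix a point $z$ inside an arc. Let $t$ and $\mathbf n$ be the tangential and normal derivatives of $H$ at $z$. For small $x$,
\[
 F(H(z)+x)=F(H(z))+F_0(x),\qquad F_0(x)=\min_{w\in W_0}wx,
\]
where $W_0$ consists of the $w$ that attain the minimum at $H(z)$. Differentiating \eqref{F} gives $F_0(t+y\mathbf n)=\tau+yp_\pm$ for $\pm y\ge0$. In the same way, for small $x$,
\[
 F_0(t+x)=\tau+F_1(x),\qquad F_1(x)=\min_{w\in W_1}wx,\qquad W_1=\{w\in W_0:wt=\tau\}.
\]
Thus $F_1(\mathbf n)=p_+$ and $F_1(-\mathbf n)=-p_-$.

Take a generic $x_0$, so that the line $x_0+y\mathbf n$ crosses the root hyperplanes one at a time. The path $y\mapsto F_1(x_0+y\mathbf n)$ is piecewise linear. Its slope is $p_-$ near $-\infty$ and $p_+$ near $+\infty$. At a break, the minimizing element changes from $w$ to $s_\beta w$ for a positive root $\beta$. Both lie in $W_1$, so $\beta(\tau)=0$. The slope changes from $p=w\mathbf n$ to $s_\beta p=p-\beta(p)\beta^\vee$, and concavity gives $\beta(p)>0$. This is \eqref{chain}, and part (3) is proved.

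\subsection{The height of the layers}\label{sec:height}
Suppose that $\sup_De^{u_i^k}=o(\La_k^2)$ along a subsequence. We show that $\nu_i(D)=0$, which is part (4).

Let $z_k\to z\in D$, and put
\[
 P_k(y)=\frac{\Phi_k(z_k+y/\La_k)v_i}{\|\Phi_k(z_k)\|_{V_i}} .
\]
Along a subsequence, $P_k\to P(y)=\hat g\,e^{yX(z)}v_i$ locally uniformly on $\C$, for some $\hat g\in\operatorname{End}V_i$. Proposition~\ref{small} bounds $\log\|P_k\|$ in $L^1(B_1)$, so $P\not\equiv0$. Moreover
\[
 \Delta\log\|P_k\|^2=4\La_k^{-2}e^{u_i^k}\to0 ,
\]
so $\log\|P\|$ is harmonic. Therefore $P$ has no zeros and $P\wedge P'=0$. Being of exponential type, it equals $e^{\lambda y}P(0)$. The characteristic polynomial of $X(z)$ on $V_i$, applied to $d/dy$, annihilates $P$. So $\lambda$ is an eigenvalue of $X(z)$, and
\[
 -\La_k^{-1}\p U_i^k(z_k)=\frac{\langle P_k'(0),P_k(0)\rangle}{\|P_k(0)\|^2}\longrightarrow\lambda .
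\]

Hence the distance from $-\La_k^{-1}\p U_i^k$ to the spectrum of $X$ tends to zero locally uniformly in $D$. Outside a discrete set, the distinct eigenvalues are locally holomorphic functions with distinct values. By continuity, on a small disk a subsequence of $-\La_k^{-1}\p U_i^k$ converges uniformly to one of them. So $U_i^\infty$ is harmonic outside a discrete set. Since $\nu_i$ has no atoms, $\nu_i(D)=0$.

\subsection{The bound for the W-invariants}\label{sec:apriori}
\begin{proof}[Proof of Proposition~\ref{apriori}]
With $\La=16+\sup_{B_1}\cW$, Proposition~\ref{small} gives $\|U+2\Xi(0)\|_{L^1(B_{3/4})}\le C\La$. Testing $\Delta U_i=-4e^{u_i}$ against a cutoff function proves \eqref{massbound}.

Suppose \eqref{Wbound} fails. Then there are solutions $u^k$ with $\sup_{B_{1/2}}\cW_k/\mathcal E_k\to\infty$, where $\cW_k=\cW[u^k]$ and either
\[
 \mathcal E_k=1+\int_{B_1}|\nabla U^k|\quad\text{for all }k,\qquad\text{or}\qquad \mathcal E_k=1+\Bigl(-\int_{B_1}U_i^k\Bigr)^+\quad\text{for all }k .
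\]
Let $z_k$ maximize $(1-|z|)^4\cW_k(z)$ on $\overline B_1$. Put $r_k=(1-|z_k|)/2$ and $\La_k=r_k\cW_k(z_k)$. Then
\begin{equation}\label{select}
 \mathcal E_k=o(r_k^3\La_k),\qquad \cW_k\le16\La_k/r_k\quad\text{on }B_{1-r_k}\supset B_{r_k}(z_k).
\end{equation}
In particular $r_k^3\La_k\to\infty$. The rescaled solutions $\hat u^k(y)=u^k(z_k+r_ky)+2\log r_k$ satisfy \eqref{Wscale} on $B_1$, and $\cW[\hat u^k](0)=\La_k$. By Section~\ref{sec:fold}, their limit $\hat U^\infty$ has $I_a(-\p\hat U^\infty)=Q_a$ with some $Q_a(0)\ne0$. So $\hat U^\infty$ is not constant on $B_{1/2}$.

In the first case, $\int_{B_1}|\nabla\hat U^k|\le\mathcal E_k/r_k=o(\La_k)$, which is a contradiction.

In the second case, apply Proposition~\ref{small} to $u^k$ with $\La=16\La_k/r_k$. On $D_k=B_{1-3r_k/2}$ it gives a map $\Xi$ with dominant values such that
\[
 \int_{D_k}|U^k+2\Xi|\le C\log\La_k .
\]
Since $U_i^k$ is superharmonic, $-\int_{D_k}U_i^k\le\mathcal E_k$. Since $\g$ is simple, all entries of $A^{-1}$ are positive, so $|x|\le C\omega_i(x)$ for dominant $x$. Hence $\int_{D_k}|\Xi|$, and then $\int_{D_k}|U^k|$, are at most $C(\mathcal E_k+\log\La_k)$. As $B_{r_k/2}(z_k)\subset D_k$, \eqref{rescale} and \eqref{select} give
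\[
 \int_{B_{1/2}}|\hat U^k|\le Cr_k^{-2}(\mathcal E_k+\log\La_k)=o(\La_k).
\]
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Applying \eqref{Wbound} on small fixed disks shows that \eqref{scale} implies \eqref{Wscale}. The theorem now follows from Sections~\ref{sec:fold}--\ref{sec:height}.
\end{proof}

\subsection{Realization of the line masses}
\begin{proof}[Proof of Theorem~\ref{real}]
Put $p=p_-$, $w_j=s_{\beta_j}\cdots s_{\beta_1}$, and $w=w_m$, so that $wp=p_+$. Let $L$ be the centralizer of $\tau$ in $G$, and $B_L=B\cap L$. Let $P_\pm\subset L$ be the parabolic subgroups whose roots satisfy $\pm\alpha(p)\ge0$. We first find
\begin{equation}\label{b}
 b\in P_-B_L\cap P_+\dot w^{-1}B_L ,
\end{equation}
by the usual argument for opposite Bruhat cells; compare \cite{De}.

Let $S=P_-B_L/B_L$. Suppose $\dot w_{j-1}^{-1}B_L\in\overline S$, as is the case for $j=1$. The root $\alpha=-w_{j-1}^{-1}\beta_j$ of $L$ has $\alpha(p)=-\beta_j(p_{j-1})<0$, so its root subgroup lies in $P_-$. The orbit of $\dot w_{j-1}^{-1}B_L$ under this subgroup lies in $\overline S$, and $\dot w_j^{-1}B_L$ lies in the closure of that orbit. By induction, $\dot w^{-1}B_L\in\overline S$. Since $P_-P_+$ is open in $L$, the set $P_-P_+\dot w^{-1}B_L/B_L$ meets $S$. As $S$ is $P_-$-invariant, \eqref{b} follows.

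For $g\in P_\mp$, the elements $e^{tp}ge^{-tp}$ converge in $G$ as $t\to\pm\infty$. So \eqref{b} gives
\begin{equation}\label{ends}
 \log\|e^{tp}bv_i\|=t\,\omega_i(p_\mp)+O(1)\qquad(t\to\pm\infty).
\end{equation}

Now let $H=x\tau+yp$, $\phi=-\p H$, and $X=f+\sum I_a(\phi)E_a$. Then $X=g_0(\phi+Y)g_0^{-1}$ for some $g_0\in G$, with $Y$ nilpotent and $[\phi,Y]=0$. By Lemma~\ref{frame},
\[
 \Psi_k=e^{k^2\rh}b^*g_0^{-1}e^{kzX}k^{-\rh}
\]
is the frame of an entire solution, with $W_a=k^{d_a}I_a(\phi)$. We use \eqref{mulip} to discard the factors $e^{kzY}g_0^{-1}$, and then take adjoints. Locally uniformly in $z$ this gives
\begin{align*}
 \omega_i(\Xi_k)&=\log\|e^{-kH/2}b\,e^{k^2\rh}\|_{V_i}+O(\log k)\\
 &=k^2\omega_i(\rh)-\tfrac k2\,x\,\omega_i(\tau)+\log\|e^{-kyp/2}bv_i\|+O(\log k).
\end{align*}
In the second line we used that $b$ commutes with $\tau$, and that $e^{k^2\rh}$ equals $e^{k^2\omega_i(\rh)}$ times the projection onto $v_i$, up to a relative error $O(e^{-k^2})$. By \eqref{compare} and \eqref{ends}, $U^k/k+2k\rh\to x\tau+yp_\pm$ in $L^1_{\rm loc}$. The $U_i^k$ are superharmonic, so this convergence also gives \eqref{scale}.
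\end{proof}

\section{Entire solutions}\label{sec:entire}

\begin{proof}[Proof of Theorem~\ref{entire}]
Put $\mathcal M(R)=\sup_{B_R}\cW$ and $T_i(R)=2\int_0^R\sigma_i(r)\,dr/r$. The mean of $U_i$ on $\p B_R$ is $U_i(0)-T_i(R)$. Apply Proposition~\ref{apriori} to $u(R\,\cdot)+2\log R$. Since $\omega_i(\rh)>0$, for $R\ge1$ and every $i$ we obtain
\begin{equation}\label{two}
 R\,\mathcal M(R/2)\le C(1+T_i(R)),\qquad \sigma_i(R/2)\le C(1+R\,\mathcal M(R)).
\end{equation}
Here $C$ may depend on $u$.

If all $W_a$ vanish, the second inequality gives (1). If some $W_a$ is transcendental, then $\mathcal M$ grows faster than any power. Since $T_i(R)\le C+2\sigma_i(R)\log R$, the first inequality gives (3).

In the remaining case $\mathcal M(R)$ is comparable to $R^\theta$. So $\sigma_i(R)\le CR^{1+\theta}$ and $T_i(R)\ge cR^{1+\theta}$ for large $R$. For $0<\epsilon<1$,
\[
 cR^{1+\theta}\le T_i(\epsilon R)+2\sigma_i(R)\log\tfrac1\epsilon\le C\bigl(1+(\epsilon R)^{1+\theta}\bigr)+2\sigma_i(R)\log\tfrac1\epsilon .
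\]
A small fixed $\epsilon$ gives the lower bound for $\sigma_i$.

Suppose next that $\sup_{B_{R_k}}e^{u_i}=o(R_k^{2\theta})$ for some $R_k\to\infty$. The solutions $u^k=u(R_k\,\cdot)+2\log R_k$ satisfy \eqref{Wscale} on $B_1$ with $\La_k=R_k^{1+\theta}$, and $\sup_{B_1}e^{u_i^k}=o(\La_k^2)$. By Section~\ref{sec:height}, $\nu_i(B_1)=0$. But $\nu_i(\overline B_{1/2})\ge\limsup\sigma_i(R_k/2)/\La_k>0$. This contradiction completes the proof of (2).

If one component $u_i$ is bounded above, then $\sigma_i(R)=O(R^2)$. This excludes (3), and in case (2) it forces $\theta=0$. So the $W_a$ are constant. Then $\Psi=g\exp(zX)$ with $X=f+\sum W_aE_a$, which is \eqref{orbit}. Conversely, assume \eqref{orbit}. The function $P=g\exp(zX)v_i$ satisfies $P'=(\Ad(g)X)P$, so for every $i$,
\[
 e^{u_i}=\p\pb\log\|P\|^2\le\frac{\|P'\|^2}{\|P\|^2}\le\|\Ad(g)X\|_{V_i}^2 .
\]
The bijection with the pairs $(Kg,X)$ follows from Lemma~\ref{frame}.
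\end{proof}

\section{Global problems and examples}\label{sec:ex}

\subsection{The Gelfand problem}
\begin{proof}[Proof of Corollary~\ref{gelfand}]
The functions $u^k=v_k+\log(\lambda_k/8)$ solve \eqref{toda} with $A=(2)$. By Green's formula, $v_k/m_k$ is bounded in $W_0^{1,r}$ for $r<2$. So Theorem~\ref{main} applies with $\La_k=m_k$, and $q=(\p v)^2$ is holomorphic.

Near the boundary we use the standard consequence of moving planes and the planar Kelvin transform \cite{FLN,NS}. There are a collar $\omega$ of $\p\Omega$ and a constant $c>0$, depending only on $\Omega$, such that $|\{v_k\ge v_k(x)\}|\ge c$ for all $x\in\omega$. Thus $\lambda_ke^{v_k}\le m_k/c$ in $\omega$. No mass is lost at the boundary, so $-\Delta v$ is a probability measure and $v$ is its Green potential. By Theorem~\ref{main}(3) this measure is singular, so it vanishes on $\omega$. Hopf's lemma then gives $q\ne0$ on $\p\Omega$. Hence $Z=\{q=0\}$ is finite.

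By \eqref{fold}, near each point outside $Z$ the function $v$ is either harmonic or equal to $\min(c_++\psi,c_--\psi)$, where $(\p\psi)^2=q$. So the support $\Gamma$ of $\Delta v$ is locally empty or a single trajectory arc, with density $2|\nabla\psi|=4|q|^{1/2}$. The components of $\Gamma\setminus Z$ are therefore complete trajectories of finite $|q|^{1/2}$-length. They are closed or they join zeros of $q$.

Only finitely many trajectories end at each zero. No closed trajectory lies in a small disk about a zero, so infinitely many closed ones in $\Gamma$ would accumulate at a point outside $Z$. The local description excludes this. Thus $\Gamma$ is a finite graph.

On the annulus, $\zeta^2(\p_\zeta v)^2$ is holomorphic and is real on both boundary circles, so it is constant. Hence $v$ is a concave function of $\log|\zeta|$, with slopes $\pm c'$, that vanishes at both ends. Its corner is at $|\zeta|=\sqrt R$, and $c'$ is fixed by the total mass. The limit is unique, so the whole sequence converges.
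\end{proof}

\subsection{Sources of large strength}
Let $(\Sigma,g)$ be a closed oriented surface with Gauss curvature $K_g$, and let $S\subset\Sigma$ be finite. Consider solutions of
\[
 \Delta_gu_i^k+4\sum_ja_{ij}e^{u_j^k}=2K_g+4\pi\sum_{x\in S}\gamma_i^k(x)\delta_x,\qquad\gamma_i^k(x)>-1,
\]
whose regular parts are continuous, with $\La_k=\max_{i,x}\gamma_i^k(x)\to\infty$. In rank one these are spherical metrics with large cone angles. Pass to a subsequence with $\gamma_i^k(x)/\La_k\to\alpha_i(p_x)$, where $p_x\in\hR$.

\begin{corollary}
The conclusions of Theorem~\ref{main} hold in conformal charts of $\Sigma\setminus S$. The $Q_a\,dz^{d_a}$ are meromorphic differentials on $\Sigma$ with poles of order at most $d_a$, and $Z$ is finite. At each $x\in S$, the limit measure on $\Sigma$ has $\nu(\{x\})=p_x-w_xp_x$ for some $w_x\in W$.
\end{corollary}

\begin{proof}
In a conformal chart, adding the logarithm of the conformal factor to $u_i^k$ gives \eqref{toda}. Integrating the equation shows that the masses are $O(\La_k)$, so Green's formula gives \eqref{scale}. By Theorem~\ref{main}(1), $Q_a\,dz^{d_a}$ does not depend on the chart.

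By \cite[Section~3.2]{Nie}, in a chart centered at $x$ the function $z^{d_a}W_a[u^k]$ is holomorphic at $0$. Its value there is a fixed polynomial in the vector $p_\gamma$ defined by $\alpha_i(p_\gamma)=\gamma_i^k(x)$, and the leading part of this polynomial is $I_a(-p_\gamma)$. By the maximum principle, $z^{d_a}Q_a$ is holomorphic at $0$ with value $I_a(-p_x)$.

On the other hand, Green's formula gives $r\,\p U^\infty(ry)\to(p_x-\nu(\{x\}))/y$ in $L^1_{\rm loc}(\C\setminus\{0\})$ as $r\to0$. Hence $p_x$ and $p_x-\nu(\{x\})$ have the same invariants, so they are Weyl conjugate. Finally, $Z$ is the zero set of a nonzero meromorphic differential that is a polynomial in the $Q_a$, so it is finite.
\end{proof}

\subsection{Layers and rows of bubbles}
For $A=(2)$ and $\La_k=k$, consider
\[
 e^{u^k}=\frac{k^2}{\cosh^2(2ky)}\qquad\text{and}\qquad e^{u^k}=\frac{|\varphi_k'|^2}{(1+|\varphi_k|^2)^2},\quad \varphi_k=e^{k^2}(e^{2ikz}-1).
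\]
Both sequences have $U^\infty=-2|y|h_1$ and line density $1/\pi$ on the real axis. The first is a smooth layer of height $k^2$, so Theorem~\ref{main}(4) is sharp. The second is a row of exponentially small bubbles at the points $\pi j/k$. It shows that \eqref{scale} implies no upper bound of order $\La_k^2$ for the densities.

\subsection{The chain condition in type $A_3$}\label{sec:A3}
Identify $\hR$ with the real traceless diagonal $4\times4$ matrices, and take
\[
 \tau=0,\qquad p_-=(4,-3,0,-1),\qquad p_+=(0,-1,-3,4).
\]
The two vectors are Weyl conjugate, so all the $W$-invariants match across the line. The difference $p_--p_+=4h_1+2h_2+5h_3$ has positive components.

A step in \eqref{chain} exchanges an entry with a smaller entry to its right. It therefore cannot increase the minimum of the first two entries. This minimum is $-3$ for $p_-$ and $-1$ for $p_+$, so the triple is not admissible. By Theorem~\ref{main}, it does not occur on any concentration arc.

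\begin{thebibliography}{99}
\bibitem{BR} T. Bergkvist and H. Rullg\aa rd, \emph{On polynomial eigenfunctions for a class of differential operators}, Math. Res. Lett. 9 (2002).
\bibitem{BEL} W. Bergweiler, A. Eremenko, and J. Langley, \emph{On conformal metrics of constant positive curvature in the plane}, J. Math. Phys. Anal. Geom. 19 (2023).
\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{Topological degree for a mean field equation on Riemann surfaces}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions, and R. D. Nussbaum, \emph{A priori estimates and existence of positive solutions of semilinear elliptic equations}, J. Math. Pures Appl. 61 (1982).
\bibitem{De} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings. I}, Invent. Math. 79 (1985).
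\bibitem{DS} V. Drinfeld and V. Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. 30 (1985).
\bibitem{Er} A. Eremenko, \emph{A Toda lattice in dimension 2 and Nevanlinna theory}, J. Math. Phys. Anal. Geom. 3 (2007).
\bibitem{EGLX} A. Eremenko, C. Gui, Q. Li, and L. Xu, \emph{Rigidity results on Liouville equation}, arXiv preprint (2022).
\bibitem{Fr} E. Frenkel, \emph{Opers on the projective line, flag manifolds and Bethe ansatz}, Mosc. Math. J. 4 (2004).
\bibitem{GMN} D. Gaiotto, G. Moore, and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem{JW} J. Jost and G. Wang, \emph{Classification of solutions of a Toda system in $\R^2$}, Int. Math. Res. Not. (2002).
\bibitem{KM} M. Kapovich and J. Millson, \emph{A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).
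\bibitem{KLNW} D. Karmakar, C.-S. Lin, Z. Nie, and J. Wei, \emph{Total masses of solutions to general Toda systems with singular sources}, Adv. Math.
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem{KPV} M. Kowalczyk, A. Pistoia, and G. Vaira, \emph{Maximal solution of the Liouville equation in doubly connected domains}, J. Funct. Anal. 277 (2019).
\bibitem{LLWYZ} Y. Lee, H. Li, J. Wei, W. Yang, and L. Zhang, \emph{The topological degree of the regular $SU(3)$ Toda system}, arXiv:2611.20013; \emph{Degree counting for singular $SU(3)$ Toda systems}, arXiv:2611.40595.
\bibitem{LSav} A. Leznov and M. Saveliev, \emph{Group-theoretical methods for integration of nonlinear dynamical systems}, Birkh\"auser, 1992.
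\bibitem{LS} Y. Y. Li and I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994).
\bibitem{LWY} C.-S. Lin, J. Wei, and D. Ye, \emph{Classification and nondegeneracy of $SU(n+1)$ Toda system with singular sources}, Invent. Math. 190 (2012).
\bibitem{LYZ} C.-S. Lin, W. Yang, and X. Zhong, \emph{A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$}, J. Differential Geom. 114 (2020).
\bibitem{NS} K. Nagasaki and T. Suzuki, \emph{Asymptotic analysis for two-dimensional elliptic eigenvalue problems with exponentially dominated nonlinearities}, Asymptotic Anal. 3 (1990).
\bibitem{Nie} Z. Nie, \emph{Analysis of blowup masses in constant-coefficient Toda systems: W-invariants and Weyl orbits}, arXiv:2610.38905.
\bibitem{Nie2} Z. Nie, \emph{Weyl chambers, asymptotic expansions, and blowup analysis of explicit Toda solutions}, arXiv:2610.30767.
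\bibitem{SS} E. Sandier and S. Serfaty, \emph{Limiting vorticities for the Ginzburg--Landau equations}, Duke Math. J. 117 (2003).
\bibitem{Wa} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.
\end{thebibliography}

\end{document}
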